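\documentclass[oneside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\acat}{\mathcal{A}}
\newcommand{\ccat}{\mathcal{C}}
\newcommand{\ecat}{\mathcal{E}}
\newcommand{\kcat}{\mathcal{K}}
\newcommand{\ncat}{\mathcal{N}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Isog}{\mathrm{Isog}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\seq}{\mathrm{seq}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
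\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\numberwithin{equation}{section}

\title{Stable homotopy theory is algebraic up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finite spectra are equivalent to an algebraic model built from $BP_{*}BP$-comodules once isogenies of quasi-polynomial degree are inverted. This holds at every prime and needs no chromatic localization, and the equivalence is one of symmetric monoidal stable $\infty$-categories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we measure how far the stable homotopy category is from being algebraic. Fixing an arbitrary prime $p$, we prove that on complexes of dimension at most $d$, and up to torsion of order $p^{(\log d)^{O(1)}}$,
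\begin{enumerate}
\item the deformation which encodes the Adams--Novikov spectral sequence is trivial, and
\item finite $p$-local spectra, with their smash product and their higher homotopies, are the same as perfect modules over the Adams--Novikov cobar complex.
\end{enumerate}

Franke's conjecture, proved by Patchkoria and Pstr\k{a}gowski \cite{Franke, PP}, identifies the homotopy category of $E(n)$-local spectra with that of differential $E(n)_{*}E(n)$-comodules when $2p-2 > n^{2}+n$. This statement bounds the height, takes the prime to be large, and discards higher homotopies. None of these restrictions can simply be dropped. The whole stable homotopy category is rigid \cite{Schwede}, so is its $E(1)$-localization at the prime two \cite{Roitzheim}, and mapping spectra between $E(n)$-local spectra are usually not Eilenberg--MacLane.

Our main result is that all three restrictions disappear if one allows isogenies whose degree is small compared to the torsion that is present. Let $\Omega$ be the cobar complex of $BP_{*}BP$, graded by total degree. This is a connective $\mathbf{E}_{\infty}$-algebra over $\Z_{(p)}$ with
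\[
\pi_{i} \Omega \simeq \bigoplus_{t-s = i} \Ext^{s,t}_{BP_{*}BP}(BP_{*}, BP_{*}),
\]
and its modules form Franke's model for $BP_{*}BP$. Write $\Sph$ for the $p$-local sphere. For $R = \Sph$ or $R = \Omega$, consider the sequences $(X_{n})$ of finite $R$-modules such that $X_{n}$ has its cells in dimensions between $-p^{f(n)}$ and $p^{f(n)}$, for some polynomial $f$. The number of cells is not restricted. The \emph{isogeny $\infty$-category} $\Isog(R)$ is obtained from these by inverting all scalars $(p^{g(n)})$, where $g$ is a polynomial, and splitting idempotents.

\begin{theorem}[Algebraicity up to isogeny, \ref{theorem:main}]
\label{theorem:main_intro}
At every prime $p$, there is an equivalence
\[
\Isog(\Sph) \simeq \Isog(\Omega)
\]
of symmetric monoidal stable $\infty$-categories. It takes sequences of spheres to the corresponding shifts of $\Omega$, and it preserves homotopy groups and $BP$-homology groups up to isogeny.
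\end{theorem}

This is much finer than Serre's comparison of spectra with chain complexes. In dimension $d$, the latter needs isogenies whose degree is exponential in $d$ \cite{Mathew}.

\begin{example}
Let $X_{n}$ be the $2p^{n}$-skeleton of $B\Z/p$. Its reduced integral homology is annihilated by $p$. The group $\widetilde{KU}{}^{0}(X_{n})$ has order $p^{p^{n}}$ and is generated by $p-1$ elements, so that the identity of $X_{n}$ has order at least $p^{p^{n}/(p-1)}$. Thus $(X_{n})$ is a non-zero object of $\Isog(\Sph)$ whose chain complex is isogenous to zero.
\end{example}

Here is a concrete case of the comparison. We call a finite complex with even cells \emph{pure} if it has a self-map which realizes multiplication by $1+p$ on the formal group, see Definition \ref{definition:pure}. Even spheres, stunted complex projective spaces and skeleta of $BP$ are pure, as are their duals and smash products.

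\begin{corollary}[\ref{corollary:pure}]
\label{corollary:pure_intro}
There is a polynomial $f$, depending only on $p$, with the following property. If $P$ is a connective pure complex, $\lambda \geq 2$ and $0 \leq i \leq p^{\lambda}$, then there are homomorphisms
\[
\pi_{i} P \longleftarrow G \longrightarrow \bigoplus_{t-s=i} \Ext^{s,t}_{BP_{*}BP}(BP_{*}, BP_{*}P)
\]
whose kernels and cokernels are annihilated by $p^{f(\lambda)}$. Moreover, $p^{f(\lambda)}$ times any primitive element of $BP_{i}P$ is spherical.
\end{corollary}

\begin{warning}
Theorem \ref{theorem:main_intro} says nothing about complexes annihilated by a small power of $p$, such as $\Sph/p$. Some loss of this kind is forced by the rigidity theorems above. We make no attempt to find the best polynomials.
\end{warning}

The proof of Franke's conjecture rests on two properties of comodules, finite cohomological dimension and sparseness. We now describe what replaces each of them.

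\subsection{The Adams--Novikov filtration}

The cohomology of $BP_{*}BP$ is non-zero in filtrations proportional to the stem. Up to a small isogeny, however, only logarithmically many filtrations matter. In algebra this is a short argument with the de Rham complex. The topological statement is the following.

\begin{theorem}[\ref{theorem:filtration}]
Let $Y$ be any connective $p$-local spectrum, $r \geq 1$ and $i \leq 2p^{r}-2$. Then the elements of $\pi_{i}Y$ of Adams--Novikov filtration greater than $r$ are annihilated by $p^{r^{2}(r+1)/2}$.
\end{theorem}

We climb the tower of Ravenel's spectra $X(m)$, as Devinatz, Hopkins and Smith do in their proof of the nilpotence theorem \cite{DHS}. Each step is a torsor under a spherical form of the additive group, and we show that integration of polynomials lifts to the sphere with the same denominators as in algebra.

\subsection{Weights}

Sparseness comes from the action of the $(p-1)$-st roots of unity on formal groups. We use the unit $u = 1+p$ in their place. Multiplication by $u$ defines a natural automorphism $\theta$ of all even comodules. We form an $\infty$-category $\kcat$ of synthetic spectra equipped with an automorphism which reduces to $\theta$ modulo the deformation parameter $\tau$. The parameter has non-zero weight, and so the difference between $\kcat$ and comodules is controlled by the numbers $u^{j}-1$. By the vanishing results above, only logarithmically many values of $j$ contribute. Adjoining $\tau$ to $\kcat$ freely gives an $\infty$-category which maps to both synthetic spectra and the trivial deformation, and Theorem \ref{theorem:deformation} says that both functors are equivalences up to isogeny. Theorem \ref{theorem:main_intro} follows by passing to generic fibres.

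\subsection{Summary of contents}

In \S\ref{section:isogeny}, we define the algebraic model and the isogeny $\infty$-categories. \S\ref{section:vanishing} is devoted to the two vanishing results. In \S\ref{section:weights}, we construct $\kcat$ and compare mapping spectra. In \S\ref{section:algebraicity}, we show that the deformation is trivial up to isogeny and deduce the main theorem.

\subsection{Background on algebraicity and weights}

Bousfield classified $K$-local spectra at odd primes \cite{Bousfield}, and Franke proposed an algebraic model at each height \cite{Franke}. The resulting equivalence of homotopy categories was proved by Pstr\k{a}gowski for $p > n^{2}+n+1$ \cite{PstChromatic} and by Patchkoria and Pstr\k{a}gowski in the predicted range \cite{PP}. Barkan made it monoidal at large primes \cite{Barkan}. The closest precedent for the form of Theorem \ref{theorem:main_intro} is the work of Barthel, Schlank and Stapleton \cite{BSS}, who obtain a symmetric monoidal equivalence of $\infty$-categories by fixing the height and letting the prime tend to infinity. We fix the prime, allow all heights, and let the dimension tend to infinity.

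The automorphism $\theta$ is a form of Novikov's Adams operations \cite{Novikov}. Burklund used it to bound the torsion on the Adams--Novikov $E_{2}$-page, and combined this with the nilpotence theorem to obtain a sublinear bound on torsion exponents in the stable stems \cite{Burklund}. Ma and Xu used it to disprove the algebraic generating hypothesis \cite{MaXu}. The principle that weights force formality goes back to Deligne and Sullivan \cite{Deligne, Sullivan}; see Cirici and Horel \cite{CH} for torsion coefficients.

\subsection{Conventions}

All spectra are localized at $p$. Polynomials have non-negative integer coefficients. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$, and \emph{$c$-truncated} if it vanishes above degree $c$. We write $\map$ for mapping spectra, $[-,-]$ for homotopy classes, and $\Gamma_{\ccat} = \map_{\ccat}(\one, -)$. An object is annihilated by an integer if its identity is. We abbreviate $\Ext^{s,t}_{BP_{*}BP}(BP_{*}, M)$ to $\Ext^{s,t}(M)$.

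\section{Categories up to isogeny}
\label{section:isogeny}

In this short section we define the two sides of the main equivalence.

\subsection{The algebraic model}

Let $\acat$ be Hovey's stable $\infty$-category of even $BP_{*}BP$-comodules \cite{Hovey}. Equivalently, one may use even $p$-local $MU_{*}MU$-comodules. It underlies a symmetric monoidal model structure on chain complexes of comodules. The shifts of $BP_{*}$ are compact generators, and maps from them into a comodule are given by $\Ext$-groups.

\begin{construction}
Let $L \in \acat$ be the comodule $BP_{*}S^{-2}$, placed in homological degree two. The sums
\[
\one[\tau] = \bigoplus_{k \geq 0} L^{k}, \qquad \one[\tau^{\pm 1}] = \bigoplus_{k \in \Z} L^{k}
\]
of its tensor powers are commutative algebras in chain complexes of comodules. We put
\[
\acat[\tau] = \Mod_{\one[\tau]}(\acat), \qquad \Omega = \Gamma_{\acat}(\one[\tau^{\pm 1}]).
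\]
As $\one[\tau^{\pm 1}]$ is a compact generator of its modules, we have a symmetric monoidal equivalence $\Mod_{\one[\tau^{\pm 1}]}(\acat) \simeq \Mod_{\Omega}$.
\end{construction}

This is Franke's construction, in the monoidal form of Barnes and Roitzheim \cite{BR}, applied to Hovey's model structure. An even comodule $M$ determines an $\Omega$-module with homotopy groups $\bigoplus_{t-s=i} \Ext^{s,t}(M)$, and $BP_{*}S^{2k}$ determines $\Sigma^{2k}\Omega$.

\subsection{Isogenies}

\begin{construction}
\label{construction:iso}
Let $\ccat$ be a symmetric monoidal stable $\infty$-category and let $\ccat^{\seq} \subseteq \prod_{n \geq 1} \ccat$ be a small, full, stable, symmetric monoidal subcategory. The sequences $(p^{g(n)})$, with $g$ a polynomial, form a multiplicative set $W$ of endomorphisms of the unit. We write $\ccat^{\iso}$ for the Verdier quotient of $\ccat^{\seq}$ by the thick tensor ideal of objects annihilated by an element of $W$. It is symmetric monoidal and stable, and by \cite[\S 3]{Balmer} we have
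\[
[X, Y]_{\ccat^{\iso}} \simeq W^{-1} \prod_{n} [X_{n}, Y_{n}].
\]
\end{construction}

\begin{definition}
Let $R$ be $\Sph$ or $\Omega$. An $R$-module has \emph{size at most $\lambda$} if it is a finite iterated extension of modules $\Sigma^{i}R$ with $|i| \leq p^{\lambda}$. Let $\Mod_{R}^{\seq}$ consist of the sequences $(X_{n})$ whose size is bounded by a polynomial in $n$. The \emph{isogeny $\infty$-category} $\Isog(R)$ is the idempotent completion of $\Mod_{R}^{\iso}$.
\end{definition}

\section{Horizontal vanishing lines up to isogeny}
\label{section:vanishing}

In this section we show that high Adams--Novikov filtration is torsion of small order, first in topology and then in algebra.

\subsection{Integration over the sphere}

\begin{lemma}
\label{lemma:integration}
Let $m, r \geq 1$, let $A = \Sigma^{\infty}_{+} \Omega^{2} S^{2m+1}$ and let $\bar{A}$ be its augmentation ideal. There is a fibre sequence of left $A$-modules
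\[
I \longrightarrow \bar{A} \xrightarrow{\ \delta \ } S^{2m-1},
\]
where $A$ acts on the sphere through the augmentation, and a map of modules $I' \to I$ with $(2p^{r}-1)$-connective cofibre, such that the composite $I' \to \bar{A}$ is annihilated by $p^{r}$.
\end{lemma}

\begin{proof}
By the theorems of May and Snaith \cite{May, Snaith}, $A$ is the free $\mathbf{E}_{2}$-ring on $S^{2m-1}$. We grade it by giving the generator weight one, and work with non-negatively graded modules and maps of weight zero. Let $\delta$ be the projection of $\bar{A}$ onto its part of weight one, $D = S^{2m-1}$.

The bar construction $\Sph \otimes_{A} \Sph \simeq \Sigma^{\infty}_{+} \Omega S^{2m+1}$ is given in weight $k$ by $S^{2mk}$. Its homology is the coalgebra underlying $\ocal = \Z_{(p)}[t]$, with $t$ primitive of weight one. For a module $M$, we write $H(M)$ for the $\ocal$-comodule $H_{*}(\Sigma \Sph \otimes_{A} M)$. Then $H(\bar{A}) = \ocal/\Z_{(p)}$, and $H(D) = \ocal \, dt$ is cofree on a class of weight one. The comodule map induced by $\delta$ takes $t$ to $dt$, and so it is the de Rham differential.

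Put $q = p^{r}$. Let $\iota \colon M \to \bar{A}$ be the part of a minimal cell structure generated in weights $\leq q-1$, and let $N \to D$ be the part generated in weights $\leq q$. Writing $\ocal_{<q}$ for the polynomials of degree less than $q$, we have
\[
H(M) = \ocal_{<q}/\Z_{(p)}, \qquad H(N) = \ocal_{<q} \, dt.
\]
The map $\delta$ lifts to $\delta' \colon M \to N$, and we let $I'$ be the fibre of $\delta'$. The module $\bar{A}/M$ is $(2mq-1)$-connective and $D/N$ is $(2mq+1)$-connective, so the cofibre of $I' \to I$ is $(2q-1)$-connective. It remains to find $\sigma \colon N \to \bar{A}$ with $\sigma \delta' \simeq q \iota$.

We claim that for $X = M$ and $X = N$, the functor $H$ identifies $[X, \bar{A}]$ with the group of comodule maps. Granting this, the formula
\[
t^{k-1}dt \mapsto \tfrac{q}{k} \, t^{k}, \qquad 1 \leq k \leq q,
\]
has $p$-integral coefficients and is rationally a multiple of the inverse of the de Rham differential. It is therefore a comodule map, and it is realized by the needed $\sigma$.

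To prove the claim, resolve $\bar{A}$ using the monad $\Sph \otimes_{A} -$. This resolution is finite and convergent in each weight, as $\bar{A}$ lies in positive weights. Applying $\map_{A}(X, -)$ gives a cosimplicial spectrum whose terms are finite sums of $\Sph$, since every cell of weight $k$ involved has the same dimension. Thus $\map_{A}(X, \bar{A})$ is a finite spectrum, and its homology is computed by the cobar complex for $\Ext_{\ocal}(H(X), H(\bar{A}))$. We will show that modulo $p$ this $\Ext$ is one-dimensional and lies in degree zero. Then $\map_{A}(X, \bar{A}) \simeq \Sph$, and the claim follows from the Hurewicz theorem.

For the rest of the proof we work over $\F_{p}$. Since $\ocal$ is cofree on a class of weight zero and $H(X)$ lies in positive weights,
\[
\Ext^{s}_{\ocal}(H(X), \ocal/\F_{p}) \simeq \Ext_{\ocal}^{s+1}(H(X), \F_{p}).
\]
The dual of $\ocal$ is a divided power algebra with basis $\gamma_{i}$, and it is free over the subalgebra $\Lambda$ generated by $\gamma_{q}, \gamma_{pq}, \ldots$. As $\binom{q-1}{i}$ is a unit for $0 \leq i < q$, the module $\ocal_{<q}$ is induced from the trivial $\Lambda$-module spanned by $t^{q-1}$. The cohomology of $\Lambda$ vanishes in weight $q-1$, and in weight $q$ it is a single $\F_{p}$ in degree one. Hence $\Ext_{\ocal}^{*}(\ocal_{<q}, \F_{p}) = 0$, while $\Ext_{\ocal}^{*}(\ocal_{<q} \, dt, \F_{p})$ is $\F_{p}$ in degree one. The second statement settles the case of $N$. The first gives
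\[
\Ext_{\ocal}^{s+1}(\ocal_{<q}/\F_{p}, \F_{p}) \simeq \Ext^{s}_{\ocal}(\F_{p}, \F_{p}),
\]
which in weight zero is $\F_{p}$ for $s = 0$ and vanishes otherwise. This settles the case of $M$.
\end{proof}

\subsection{The topological vanishing line}

Let $X(m)$ be the Thom spectrum of $\Omega SU(m) \to \Omega SU \simeq BU$. It is an $\mathbf{E}_{2}$-ring, $X(1) = \Sph$, and the cofibre of $X(m) \to MU$ is $2m$-connective. We will use three standard facts.
\begin{enumerate}
\item[(X1)] There is a ring map $A \to X(m)$ with $X(m) \otimes_{A} \Sph \simeq X(m+1)$, where $A = \Sigma^{\infty}_{+} \Omega^{2} S^{2m+1}$. It is obtained by taking Thom spectra in the fibre sequence $\Omega^{2}S^{2m+1} \to \Omega SU(m) \to \Omega SU(m+1)$ of double loop spaces, see \cite{DHS, Beardsley}.
\item[(X2)] For $k \leq m+1$, we have $X(m+1)_{*}X(k) \simeq X(m+1)_{*}[b_{1}, \ldots, b_{k-1}]$ \cite[\S 1]{DHS}. In particular, $X(m) \to X(m+1)$ is split injective after tensoring with $X(m+1)$.
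\item[(X3)] For $p^{k} \leq m < p^{k+1}$, the spectrum $X(m)$ is a sum of suspensions of a spectrum $T(k)$ which depends only on $k$ \cite[6.5.1]{Ravenel}. In particular, there is a map of spectra $X(m) \to X(p^{k})$ under $\Sph$.
\end{enumerate}

\begin{lemma}
\label{lemma:one_step}
Let $J$ and $J'$ be the fibres of the units of $X(m)$ and $X(m+1)$. Let $Y$ be connective and $i \leq 2p^{r}-2$. If $x \in \pi_{i}(J' \otimes Y)$ lifts to $J' \otimes J' \otimes Y$, then $p^{r}x$ lifts to $J \otimes J' \otimes Y$.
\end{lemma}

\begin{proof}
Write $R = X(m)$ and $R' = X(m+1)$. By assumption, $x$ vanishes in $R'$-homology, so every map of spectra into an $R'$-module sends it to zero. We have to show that its image $y \in \pi_{i}(R \otimes J' \otimes Y)$ is annihilated by $p^{r}$.

Let $F = \fib(R \to R')$, so that $F \simeq R \otimes_{A} \bar{A}$ by (X1). The multiplication $R \otimes R' \to R'$ induces a map $\beta \colon R \otimes J' \to F$ over $R$. By (X2), the composite $F \to R \to R \otimes R'$ is null, which gives a map $\alpha \colon F \to R \otimes J'$ over $R$. It follows that $1 - \alpha\beta$ factors through the $R'$-module $\Sigma^{-1} R \otimes R'$, so that $y = \alpha \beta y$.

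The class $\beta y$ maps to zero in $R \otimes_{A} S^{2m-1} \otimes Y \simeq \Sigma^{2m-1} R' \otimes Y$. In the notation of Lemma \ref{lemma:integration}, it therefore lifts to $R \otimes_{A} I \otimes Y$, and by connectivity further to $R \otimes_{A} I' \otimes Y$. Hence $p^{r} \beta y = 0$, and so $p^{r}y = 0$.
\end{proof}

Let $J_{\infty} = \fib(\Sph \to MU)$. Recall that a class in $\pi_{*}Y$ has Adams--Novikov filtration at least $s$ if it lifts to $J_{\infty}^{\otimes s} \otimes Y$.

\begin{theorem}
\label{theorem:filtration}
Let $Y$ be connective, $r \geq 1$ and $i \leq 2p^{r}-2$. Then the elements of $\pi_{i}Y$ of Adams--Novikov filtration greater than $r$ are annihilated by $p^{r^{2}(r+1)/2}$.
\end{theorem}

\begin{proof}
Let $J_{k} = \fib(\Sph \to X(p^{k}))$. These spectra are connective and $J_{0} = 0$. Consider the subgroups
\[
F(k_{0}, \ldots, k_{r}) = \mathrm{im}\big(\pi_{i}(J_{k_{0}} \otimes \cdots \otimes J_{k_{r}} \otimes Y) \to \pi_{i}Y\big),
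\]
which are symmetric in the indices. The cofibre of $J_{r} \to J_{\infty}$ is $(2p^{r}-1)$-connective, so the elements in question lie in $F(r, \ldots, r)$. For $k \geq 1$, Lemma \ref{lemma:one_step} with $m = p^{k}-1$, together with (X3), gives
\[
p^{r} F(k, k, k_{2}, \ldots, k_{r}) \subseteq F(k-1, k, k_{2}, \ldots, k_{r}).
\]
That is, a repeated index can be lowered by one at the cost of a factor of $p^{r}$. We lower $r$ of the indices to $r-1$, then $r-1$ of those to $r-2$, and so on. After $r(r+1)/2$ steps we reach $F(0, 1, \ldots, r) = 0$.
\end{proof}

\subsection{The algebraic vanishing line}

\begin{proposition}
\label{proposition:de_rham}
Let $M$ be a comodule which is free over $BP_{*}$ and concentrated in non-negative degrees. If $s > r \geq 1$ and $t - s \leq 2p^{r}-2$, then $\Ext^{s,t}(M)$ is annihilated by $p^{r^{2}}$.
\end{proposition}

\begin{proof}
The cobar complex shows that $\Ext^{s,t}(M) = 0$ unless $t \geq 2s$, so we may assume $t \leq 2(t-s) < 2p^{r+1}-2$. It also shows that $\Ext^{*,t}$ of a comodule depends only on its part in degrees at most $t$. In those degrees, $BP_{*}BP$ agrees with $BP_{*}[t_{1}, \ldots, t_{r}]$.

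Let $DR^{\bullet}$ be the de Rham complex of the comodule algebra $BP_{*}BP$ over $BP_{*}$. This is a complex of comodules with $H^{0} = BP_{*}$. In degrees at most $t$, we have $DR^{j} = 0$ for $j > r$. Moreover, $H^{j}(DR^{\bullet})$ is annihilated there by $p^{r}$ for $j > 0$. Indeed, by the Cartan formula for $t_{i} \, \partial / \partial t_{i}$, the cohomology in multidegree $(k_{1}, \ldots, k_{r})$ is annihilated by each $k_{i}$, and $k_{i} < p^{r+1}$.

Each $M \otimes DR^{j}$ is a $BP_{*}BP$-module in comodules, hence an extended comodule, and so has no higher $\Ext$. Thus the spectral sequence with
\[
E_{2}^{a,j} = \Ext^{a,t}(M \otimes H^{j}(DR^{\bullet}))
\]
converges to zero in total degree $s > r$. The group $E_{2}^{s,0} = \Ext^{s,t}(M)$ is therefore exhausted by the differentials from the rows $1 \leq j \leq r$, each of which is annihilated by $p^{r}$.
\end{proof}

\section{Weights on synthetic spectra}
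\label{section:weights}

In this section we construct an $\infty$-category which maps to both synthetic spectra and $\acat[\tau]$, and we compare mapping spectra along the two functors.

\subsection{Recollections on synthetic spectra}

Let $\Syn$ be the $p$-localization of Pstr\k{a}gowski's $\infty$-category of even $MU$-based synthetic spectra \cite{PstSynthetic}. By an \emph{even complex} we mean a finite $p$-local spectrum with cells in even dimensions. We use the following properties.
\begin{enumerate}
\item[(S1)] $\Syn$ is stable and presentably symmetric monoidal, with compact unit. There is a fully faithful symmetric monoidal functor $\nu$ from even complexes to $\Syn$ which preserves cofibre sequences of even complexes.
\item[(S2)] There is a map $\tau \colon L \to \one$, where $L = \Sigma^{2} \nu S^{-2}$. Inverting $\tau$ yields $\Mod_{\Sph}$, and takes $\nu P$ to $P$.
\item[(S3)] The cofibre of $\tau$ is a commutative algebra, and its modules are equivalent to $\acat$ as a symmetric monoidal $\infty$-category. The resulting \emph{reduction} functor $\Syn \to \acat$ takes $\nu P$ to $BP_{*}P$.
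\item[(S4)] For an even complex $P$, there is an equivalence of towers
\[
\Gamma_{\Syn}(L^{k} \otimes \nu P) \simeq \Tot \, \tau_{\geq 2k}(MU^{\otimes \bullet + 1} \otimes P).
\]
\end{enumerate}
The first three are proved in \cite[\S\S 4, 5]{PstSynthetic}; the motivic form of (S3) is due to Gheorghe, Wang and Xu \cite{GWX}. The last combines the calculation of the homotopy of synthetic analogues of $MU$-modules in \cite[\S 4]{PstSynthetic} with the $\nu MU$-nilpotent completeness of $\nu P$ \cite[Appendix A]{BHS}.

\subsection{Pure objects}

Let $u = 1+p$. Even comodules are quasi-coherent sheaves on the moduli stack of formal groups over $\Z_{(p)}$, and multiplication by $u$ is a natural automorphism of all such formal groups. It induces a monoidal automorphism $\theta$ of the identity functor on even comodules, as in \cite[\S 2]{Burklund}. Replacing $\theta$ by its inverse if necessary, we arrange that it acts on $BP_{*}S^{2}$ by $u$. Applying $\theta$ termwise to chain complexes, we obtain a symmetric monoidal automorphism of the identity of $\acat$; that is, a symmetric monoidal functor $\acat \to \acat^{B\Z}$.

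\begin{definition}
\label{definition:pure}
Let $\kcat$ be the pullback
\[
\kcat = \Syn^{B\Z} \times_{\acat^{B\Z}} \acat.
\]
Its objects are synthetic spectra $X$ with an automorphism $\phi$ and a homotopy between the reduction of $\phi$ and $\theta$. An object is \emph{pure} if its underlying synthetic spectrum is $\nu P$ for an even complex $P$. We denote such an object by $P$ as well, and call the complex itself pure.
\end{definition}

The $\infty$-category $\kcat$ is stable and presentably symmetric monoidal, and both projections preserve colimits. We have
\begin{equation}
\label{equation:fibre}
\fib\big(\Gamma_{\kcat}(X) \to \Gamma_{\acat}(X)\big) \simeq \fib\big(1 \otimes \phi - 1 \colon \Gamma_{\Syn}(L \otimes X) \to \Gamma_{\Syn}(L \otimes X)\big).
\end{equation}
In particular, the unit of $\kcat$ is compact. Pure objects are dualizable, and are closed under sums, tensor products and duals.

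Mapping spaces in $\acat$ between finite free comodules are discrete. Thus a pure object amounts to an even complex with a self-equivalence inducing $\theta$ on homology, and any map which commutes with these self-equivalences up to homotopy lifts to $\kcat$.

\begin{example}
The sphere $S^{2k}$, with the map of degree $u^{k}$, is pure. We write $L = \Sigma^{2}S^{-2} \in \kcat$; this lifts the objects of the same name in $\Syn$ and $\acat$. The $u$-th power of the canonical line bundle makes each stunted complex projective space pure.
\end{example}

\begin{example}
\label{example:skeleta}
The automorphism $\theta$ of the comodule $BP_{*}BP$ is induced by a self-map of $BP$, as is every comodule endomorphism. It restricts to the $D$-skeleton $Q_{D}$ of a minimal cell structure, which is therefore pure. The bottom cell lifts to a map $\one \to Q_{D}$ in $\kcat$, with pure cofibre $\bar{Q}_{D}$.
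\end{example}

\begin{notation}
In the rest of this section, $\lambda \geq 2$ is an integer and $P$ is a pure object whose underlying spectrum is $(-p^{\lambda})$-connective. A group or a map is \emph{bounded} if it is annihilated by $p^{f(\lambda)}$, where $f$ is a polynomial depending only on $p$. In particular, $f$ does not depend on $P$ or on any index $k$. A spectrum is \emph{negligible} if its homotopy groups in all degrees $i \leq \lambda$ are bounded. We put
\[
K_{k} = \Gamma_{\kcat}(L^{k} \otimes P), \qquad S_{k} = \Gamma_{\Syn}(L^{k} \otimes P), \qquad A_{k} = \Gamma_{\acat}(L^{k} \otimes P).
\]
There are cofibre sequences $S_{k+1} \xrightarrow{\tau} S_{k} \to A_{k}$, and $\pi_{i}A_{k} = \Ext^{2k-i, 2k}(BP_{*}P)$.
\end{notation}

\begin{lemma}
\label{lemma:estimates}
We have that
\begin{enumerate}
\item $A_{k}$ is negligible for $k > \lambda$,
\item the image of $\pi_{i}S_{k+2\lambda} \to \pi_{i}S_{k}$ is bounded for $k \geq 0$ and $i \leq \lambda$, and
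\item $S_{k}$ is negligible for $k > \lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r = \lambda+1$, so that $\lambda + p^{\lambda} \leq 2p^{r}-2$. If $k > \lambda \geq i$ then $2k-i > r$, and so (1) follows from Proposition \ref{proposition:de_rham} after suspending $P$.

For (2), it is enough to bound the image of $\pi_{i}S_{k+\lambda} \to \pi_{i}S_{k}$ when $a = 2k-i \geq 0$. Let $C = MU^{\otimes \bullet+1} \otimes P$ and write $F^{a}$ for the fibre of $\Tot \to \Tot_{a-1}$. The tower $F^{a}C$ is the Adams tower $J_{\infty}^{\otimes a} \otimes P$, see \cite[\S 2]{MNN}. The map
\[
\pi_{i}F^{a+2\lambda}(\tau_{\geq 2k+2\lambda}C) \to \pi_{i}S_{k+\lambda}
\]
given by (S4) is surjective, because $\Tot_{a+2\lambda-1}(\tau_{\geq 2k+2\lambda}C)$ is $(i+1)$-connective. The map
\[
\pi_{i}F^{a}(\tau_{\geq 2k}C) \to \pi_{i}F^{a}C
\]
is injective, because $F^{a}(\tau_{<2k}C)$ is $(i-1)$-truncated. Hence the image we want to bound is a subquotient of the image of $\pi_{i}F^{a+2\lambda}C \to \pi_{i}F^{a}C$. The latter consists of classes of filtration at least $2\lambda > r$ in a $(-p^{\lambda})$-connective spectrum, so Theorem \ref{theorem:filtration} applies.

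For (3), the cofibre of $S_{k+2\lambda} \to S_{k}$ is an extension of $2\lambda$ spectra which are negligible by (1). We conclude by (2).
\end{proof}

\begin{proposition}
\label{proposition:weights}
For all $k \geq 0$, the fibre of $K_{k} \to A_{k}$ is negligible. In particular, $K_{k}$ is negligible for $k > \lambda$.
\end{proposition}

\begin{proof}
Let $X = L^{k} \otimes P$. The automorphisms $1 \otimes \phi$ of the synthetic spectra $L^{j} \otimes X$ commute with $\tau$, and so define an automorphism $\Psi$ of the tower $(S_{k+j})_{j \geq 1}$. Since $\theta$ is monoidal and acts on $L$ by $u^{-1}$, the reduction of $1 \otimes \phi$ is $u^{j} \theta_{L^{j} \otimes X}$. By naturality, $\theta$ acts as the identity on $\pi_{*}\Gamma_{\acat}(-)$. Therefore $\Psi$ acts on $\pi_{*}A_{k+j}$ by $u^{j}$.

By Lemma \ref{lemma:estimates}(2), applied with $\lambda+1$ in place of $\lambda$, we deduce that
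\[
p^{f(\lambda)} \prod_{j=1}^{2\lambda+2} (\Psi - u^{j}) = 0 \quad \text{on } \pi_{i}S_{k+1}, \qquad i \leq \lambda+1.
\]
Thus the kernel and cokernel of $\Psi - 1$ on these groups are annihilated by $p^{f(\lambda)} \prod_{j} (u^{j}-1)$. As $0 < u^{j}-1 < p^{2j}$, they are bounded. The result follows from \eqref{equation:fibre}.
\end{proof}

\begin{corollary}
\label{corollary:retract}
Let $Q = Q_{p^{\lambda}}$ and $s = 4\lambda+6$. There is an object $U_{\lambda} \in \kcat$ with a finite filtration with layers
\[
Q \otimes (\Sigma^{-1}\bar{Q})^{\otimes a}, \qquad 0 \leq a < s,
\]
such that $p^{f(\lambda)} \colon \one \to \one$ factors through $U_{\lambda}$, for a polynomial $f$ depending only on $p$.
\end{corollary}

\begin{proof}
Let $\epsilon \colon \Sigma^{-1}\bar{Q} \to \one$ be the fibre of $\one \to Q$, and put $U_{\lambda} = \cofib(\epsilon^{\otimes s})$. This has the needed filtration, and we have to show that $\epsilon^{\otimes s}$ is bounded. It is an element of $\pi_{0}\Gamma_{\kcat}(L^{s/2} \otimes P)$, where $P = S^{s} \otimes (\bar{Q}^{\vee})^{\otimes s}$. Since $s \leq p^{\lambda+2}$, the complex $P$ is $(-p^{2\lambda+2})$-connective. Since $s/2 > 2\lambda+2$, Proposition \ref{proposition:weights} applies with $2\lambda+2$ in place of $\lambda$.
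\end{proof}

\subsection{Adjoining the deformation parameter}

To preserve tensor products, we adjoin the parameter to $\kcat$ as the generator of a free $\mathbf{E}_{\infty}$-algebra.

\begin{construction}
Let $T = \bigoplus_{k \geq 0} (L^{\otimes k})_{h\Sigma_{k}}$ be the free commutative algebra on $L$ in $\kcat$, and let
\[
\ecat = \Mod_{T}(\kcat).
\]
Multiplication by the generator defines a map $\tau \colon L \to \one$ in $\ecat$.

Let $\ccat$ be either $\Syn$ or $\acat[\tau]$. In both cases, we have symmetric monoidal functors $\kcat \to \ccat \to \acat$ whose composite is the projection, and a map $\tau \colon L \to \one$ in $\ccat$ for which there are natural cofibre sequences
\begin{equation}
\label{equation:bockstein}
\Gamma_{\ccat}(L \otimes X) \xrightarrow{\ \tau \ } \Gamma_{\ccat}(X) \longrightarrow \Gamma_{\acat}(X).
\end{equation}
The map $\tau$ extends to a map of commutative algebras from the image of $T$ to the unit of $\ccat$. Base change along it defines an exact symmetric monoidal functor $F \colon \ecat \to \ccat$ under $\kcat$ which takes $\tau$ to $\tau$.
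\end{construction}

We first check that the symmetric groups appearing in $T$ do no harm.

\begin{lemma}
\label{lemma:symmetric}
For all $k \geq 0$, the cofibre of $K_{k} \to (K_{k})_{h\Sigma_{k}}$ is negligible.
\end{lemma}

\begin{proof}
Let $U = U_{\lambda+5}$. It is built from $Q = Q_{D}$ with $D = p^{\lambda+5}$, and has $s = 4\lambda+26$ layers. By Corollary \ref{corollary:retract}, it is enough to prove the statement for $K'_{k} = \Gamma_{\kcat}(U \otimes L^{k} \otimes P)$ in place of $K_{k}$.

Put $c = \min(2k, D - p^{\lambda})$, and let $P'$ be pure and $(-p^{\lambda})$-connective. The comodule $BP_{*}(Q \otimes P')$ embeds in the extended comodule $BP_{*}(BP \otimes P')$, with cokernel in degrees above $D - p^{\lambda}$. Its higher $\Ext$-groups therefore vanish in stems below $D - p^{\lambda}$. It follows that $\Gamma_{\acat}(L^{j} \otimes Q \otimes P')$ is $c$-connective for all $j \geq k$. By (S4), the tower $\Gamma_{\Syn}(L^{j} \otimes Q \otimes P')$ has zero limit, so its terms are $(c-1)$-connective for $j \geq k$. Using \eqref{equation:fibre} and the filtration of $U$, we conclude that $K'_{k}$ is $(c-s-1)$-connective.

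We have $D - p^{\lambda} - s - 1 > \lambda$. Thus if $2k > \lambda+s+1$, then $K'_{k}$ and its homotopy orbits have no homotopy in degrees $\leq \lambda$, and there is nothing to prove.

Otherwise, $k$ is at most linear in $\lambda$, and so is the $p$-adic valuation of $k!$. As $K'_{k}$ is $(-s-1)$-connective, the homotopy orbit spectral sequence has at most $\lambda+s+3$ terms in each total degree $\leq \lambda+1$. Those in positive homological degree are annihilated by $k!$. It remains to bound the kernel of $\pi_{*}K'_{k} \to (\pi_{*}K'_{k})_{\Sigma_{k}}$. Every transposition acts by the symmetry $\gamma \in \pi_{0}\Gamma_{\kcat}(\one)$ of the invertible object $L$. This symmetry is trivial in $\acat$, so $\gamma - 1$ is bounded by Proposition \ref{proposition:weights}.
\end{proof}

\begin{proposition}
\label{proposition:comparison}
For $\ccat = \Syn$ and $\ccat = \acat[\tau]$, the cofibre of
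\[
F \colon \Gamma_{\ecat}(P) \to \Gamma_{\ccat}(P)
\]
is negligible.
\end{proposition}

\begin{proof}
Write $C_{k} = \Gamma_{\ccat}(L^{k} \otimes P)$, which is either $S_{k}$ or $\bigoplus_{j \geq k} A_{j}$. The map in question is the middle one in
\[
\bigoplus_{0 \leq k \leq \lambda} K_{k} \xrightarrow{\ a \ } \bigoplus_{k \geq 0} (K_{k})_{h\Sigma_{k}} \xrightarrow{\ F \ } C_{0} \xrightarrow{\ b \ } C_{0}/C_{\lambda+1}.
\]
The cofibre of $a$ is negligible by Proposition \ref{proposition:weights} and Lemma \ref{lemma:symmetric}. The fibre of $b$ is negligible by Lemma \ref{lemma:estimates}. On the $k$-th summand, $Fa$ is the composite of $K_{k} \to C_{k}$ with $\tau^{k}$. Hence $bFa$ is a filtered map whose $\lambda+1$ graded pieces are the maps $K_{k} \to A_{k}$, and its cofibre is negligible by Proposition \ref{proposition:weights}. The cofibre of $F$ is an extension of $\fib(b)$, $\cofib(bFa)$ and $\Sigma \cofib(a)$, which ends the proof.
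\end{proof}

\begin{corollary}
\label{corollary:pure}
Let $P$ be pure and connective, and let $0 \leq i \leq p^{\lambda}$. There are homomorphisms
\[
\pi_{i}P \longleftarrow G \longrightarrow \bigoplus_{t-s=i} \Ext^{s,t}(BP_{*}P)
\]
with bounded kernels and cokernels. The cokernel of the Hurewicz map $\pi_{i}P \to \Ext^{0,i}(BP_{*}P)$ is bounded.
\end{corollary}

\begin{proof}
After tensoring with an even sphere, we may assume that $i \in \{0,1\}$ and that $P$ is $(-p^{\lambda})$-connective. Then $\pi_{i}\Gamma_{\Syn}(P) = \pi_{i}P$ by (S1), and $\pi_{i}\Gamma_{\acat[\tau]}(P)$ is the displayed sum. We take $G = \pi_{i}\Gamma_{\ecat}(P)$ and apply Proposition \ref{proposition:comparison}. For the second part, $K_{0} \to A_{0}$ factors through $S_{0}$, and we apply Proposition \ref{proposition:weights}.
\end{proof}

\section{Algebraicity up to isogeny}
\label{section:algebraicity}

In this section we turn the estimates above into equivalences of $\infty$-categories. As before, $\ccat$ denotes either $\Syn$ or $\acat[\tau]$.

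\subsection{Triviality of the deformation}

\begin{definition}
An object of $\ecat$ or $\ccat$ has \emph{complexity at most $\lambda$} if it has a filtration with at most $\lambda$ layers, each of the form $\Sigma^{i}P$, where $|i| \leq \lambda$ and $P$ is the image of a pure object with cells in dimensions between $-p^{\lambda}$ and $p^{\lambda}$. We call the integers $i$ the \emph{shifts} of the filtration.
\end{definition}

Sequences whose complexity is bounded by a polynomial are closed under suspension, desuspension, cofibres and tensor products. Applying Construction \ref{construction:iso} to them, we obtain $\ecat^{\iso}$ and $\ccat^{\iso}$.

\begin{theorem}[Triviality of the deformation]
\label{theorem:deformation}
Both of the symmetric monoidal functors
\[
\Syn^{\iso} \longleftarrow \ecat^{\iso} \longrightarrow \acat[\tau]^{\iso}
\]
are equivalences.
\end{theorem}

\begin{proof}
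Let $X, Y \in \ecat$ have complexity at most $\lambda$. The cofibre of $\map(X, Y) \to \map(FX, FY)$ has a filtration with at most $\lambda^{2}$ layers. Each is a $j$-fold suspension, with $|j| \leq 2\lambda$, of the cofibre of $\Gamma_{\ecat}(P) \to \Gamma_{\ccat}(P)$ for a $(-2p^{\lambda})$-connective pure $P$. By Proposition \ref{proposition:comparison}, applied with $2\lambda+1$ in place of $\lambda$, there is a polynomial $g$ such that $p^{g(\lambda)}$ annihilates the kernel and cokernel of $[X,Y] \to [FX, FY]$. Hence $\ecat^{\iso} \to \ccat^{\iso}$ is fully faithful.

Now let $M \in \ccat$ have complexity at most $\lambda$, and put $e = g(\lambda+1)$. Write $M = M_{\ell}$, where $\ell \leq \lambda$, $M_{0} = 0$ and
\[
M_{j} = \cofib(g_{j} \colon FZ_{j} \to M_{j-1}),
\]
with $\Sigma Z_{j} \in \ecat$ a shifted pure object lifting the $j$-th layer. We will construct objects $X_{j} \in \ecat$ with the corresponding layers, together with maps $h_{j} \colon M_{j} \to FX_{j}$ whose cofibre is annihilated by $p^{2ej}$.

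Given $h_{j-1}$, choose $g'_{j} \colon Z_{j} \to X_{j-1}$ with $Fg'_{j} \simeq p^{e}h_{j-1}g_{j}$, and let $X_{j}$ be its cofibre. The identity of $FZ_{j}$ and the map $p^{e}h_{j-1}$ induce a map $h_{j}$ with $\cofib(h_{j}) \simeq \cofib(p^{e}h_{j-1})$. This is an extension of $\cofib(h_{j-1})$ and $M_{j-1}/p^{e}$, and the latter is annihilated by $p^{2e}$. This completes the induction.

The object $X_{\ell}$ has complexity at most $\lambda$, and $2e\ell$ is bounded by a polynomial in $\lambda$. Thus $\ecat^{\iso} \to \ccat^{\iso}$ is essentially surjective.
\end{proof}

\subsection{The generic fibre}

Let $R = \Sph$ if $\ccat = \Syn$, and $R = \Omega$ if $\ccat = \acat[\tau]$. Inverting $\tau$ gives a symmetric monoidal functor $\rho \colon \ccat \to \Mod_{R}$. It takes objects of complexity at most $\lambda$ to modules of size at most $\lambda+1$, and so induces
\[
\rho \colon \ccat^{\iso} \to \Mod_{R}^{\iso}.
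\]
We will identify the target with a quotient of the source, up to retracts.

\begin{lemma}
\label{lemma:inversion}
Suppose that $X, Y \in \ccat$ have finite filtrations by shifted pure objects, and that every shift of $X$ is at least as large as every shift of $Y$. Then $[X, Y] \to [\rho X, \rho Y]$ is a bijection.
\end{lemma}

\begin{proof}
Let $Z = X^{\vee} \otimes Y$. The spectrum $\map(\rho X, \rho Y)$ is the colimit of $\Gamma_{\ccat}(L^{-w} \otimes Z)$ over $w \geq 0$. By \eqref{equation:bockstein}, the successive cofibres are $\Gamma_{\acat}(L^{-w} \otimes Z)$ for $w \geq 1$. These are $(-2w)$-truncated, since $Z$ has non-positive shifts and there are no negative $\Ext$-groups.
\end{proof}

\begin{proposition}
\label{proposition:density}
There is a polynomial $g$ with the following property. If $X \in \Mod_{R}$ has size at most $\lambda$, where $\lambda \geq 2$, then $p^{g(\lambda)} \colon X \to X$ factors through $\rho V$ for some $V \in \ccat$ of complexity at most $g(\lambda)$.
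\end{proposition}

\begin{proof}
We use the same names for objects of $\kcat$ and their images in $\Mod_{R}$. Put $d = p^{\lambda}$. Let $\ncat_{\ell}$ be the class of modules $Y$ which receive a map $V \to Y$ with $(d+1)$-connective cofibre, where $V$ has a filtration with at most $\ell$ layers, each of the form $P$ or $\Sigma P$ with $P$ pure, and each with cells in dimensions between $-d$ and $d$. All $(d+1)$-connective modules lie in $\ncat_{0}$.

If $Y' \to Y \to Y''$ is a cofibre sequence with $Y' \in \ncat_{\ell'}$ and $Y'' \in \ncat_{\ell''}$, then $Y \in \ncat_{\ell'+\ell''}$. Indeed, the composite $\Sigma^{-1}V'' \to \Sigma^{-1}Y'' \to Y'$ lifts to $V'$ for dimension reasons, and we take $V$ to be the cofibre of the lift.

Let $B$ be the $\mathbf{E}_{1}$-ring $BP$ if $R = \Sph$, and the image of the comodule algebra $BP_{*}BP$ if $R = \Omega$. In both cases $\pi_{*}B = BP_{*}$, and the cofibre of $Q_{D} \to B$ is $(D+1)$-connective. Taking skeleta and separating even and odd generators, we see that every $(-d)$-connective free $B$-module of finite type lies in $\ncat_{2}$.

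Let $M = M_{0}$ be any $(-d)$-connective $B$-module of finite type. Realize a minimal free resolution of $\pi_{*}M$ by fibre sequences $M_{j+1} \to F_{j} \to M_{j}$. The generators of $\pi_{*}M_{j}$ are given by $\Tor_{j}^{BP_{*}}(\pi_{*}M, \F_{p})$. By the Koszul resolution on $p, v_{1}, v_{2}, \ldots$, they lie in degrees at least $-d + |v_{j-1}|$. Thus $M_{\lambda+3}$ is $(d+1)$-connective, and $M \in \ncat_{2\lambda+6}$.

Now consider $X \otimes U_{\lambda+2}$. It has $4\lambda+14$ layers of the form $Z \otimes Q$, where $Z$ is finite and $(-d)$-connective and $Q = Q_{p^{\lambda+2}}$. The fibre of $Z \otimes Q \to Z \otimes B$ is $(d+1)$-connective, so each layer lies in $\ncat_{2\lambda+6}$. Hence $X \otimes U_{\lambda+2} \in \ncat_{\ell}$ with $\ell = (4\lambda+14)(2\lambda+6)$. Let $V' \to X \otimes U_{\lambda+2}$ witness this. By Corollary \ref{corollary:retract}, multiplication by $p^{f(\lambda+2)}$ on $X$ factors through $X \otimes U_{\lambda+2}$. As $X$ has no cells above dimension $d$, it factors through $V'$.

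It remains to lift $V'$ to $\ccat$. If its $j$-th layer is $\Sigma^{i_{j}}P_{j}$, with $i_{j} \in \{0,1\}$, we lift it to $\Sigma^{i_{j}} L^{j} \otimes P_{j}$, which has shift $2j+i_{j}$. The source of the $j$-th attaching map then has shift at least $2j-1$, while the earlier layers have shift at most $2j-1$. By Lemma \ref{lemma:inversion}, all attaching maps lift in turn. The resulting object $V$ has complexity polynomial in $\lambda$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}[Algebraicity up to isogeny]
\label{theorem:main}
There is an equivalence $\Isog(\Sph) \simeq \Isog(\Omega)$ of symmetric monoidal stable $\infty$-categories. If $(P_{n})$ is a sequence of pure complexes of polynomial size, then the equivalence takes it to the sequence of $\Omega$-modules determined by the comodules $BP_{*}P_{n}$.
\end{theorem}

\begin{proof}
In each of $\ecat^{\iso}$ and $\ccat^{\iso}$, let $\mathcal{Z}$ be the class of objects $X$ for which the morphism
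\[
\big(\tau^{w(n)} \colon L^{w(n)} \otimes X_{n} \to X_{n}\big)
\]
is zero for some polynomial $w$. The equivalences of Theorem \ref{theorem:deformation} preserve $\tau$, and so they identify these classes.

If $X, Y \in \ccat$ have complexity at most $\lambda$, then Lemma \ref{lemma:inversion} gives a bijection
\begin{equation}
\label{equation:fractions}
[L^{\lambda} \otimes X, Y] \simeq [\rho X, \rho Y].
\end{equation}
When $X = Y$, it takes $\tau^{\lambda}$ to the identity. It follows that $\mathcal{Z}$ is the kernel of $\rho \colon \ccat^{\iso} \to \Mod_{R}^{\iso}$. In particular it is a thick tensor ideal, and we obtain a conservative, exact, symmetric monoidal functor
\[
\bar{\rho} \colon \ccat^{\iso}/\mathcal{Z} \to \Mod_{R}^{\iso}.
\]
The morphisms $(\tau^{w(n)})$ are invertible in the quotient, so \eqref{equation:fractions} also shows that $\bar{\rho}$ is full on homotopy categories.

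A full and conservative exact functor is faithful. Indeed, if $\bar{\rho}(h) = 0$ for $h \colon X \to Y$, then the image of $Y \to \cofib(h)$ has a retraction. We lift the retraction by fullness, and conservativity shows that $Y \to \cofib(h)$ is split injective, so that $h = 0$. Thus $\bar{\rho}$ is fully faithful.

By Proposition \ref{proposition:density}, every object of $\Mod_{R}^{\iso}$ is a retract of an object in the image of $\bar{\rho}$. We conclude that both $\Isog(\Sph)$ and $\Isog(\Omega)$ are idempotent completions of $\ecat^{\iso}/\mathcal{Z}$. The statement about pure complexes holds because all of the functors used are functors under $\kcat$.
\end{proof}

Finally, we check the remaining claims of Theorem \ref{theorem:main_intro}. Let $(a_{n})$ be a sequence of integers with $|a_{n}| \leq p^{f(n)}$ for a polynomial $f$. The sequence $(S^{a_{n}})$ is the sum of a sequence of pure complexes and the suspension of one, so it corresponds to $(\Sigma^{a_{n}}\Omega)$. Hence, if a sequence of finite spectra $(X_{n})$ corresponds to a sequence of finite $\Omega$-modules $(X'_{n})$, then
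\[
W^{-1}\prod_{n} \pi_{a_{n}}X_{n} \simeq W^{-1}\prod_{n} \pi_{a_{n}}X'_{n}.
\]
Tensoring first with skeleta $Q_{p^{g(n)}}$, for a large enough polynomial $g$, gives the same comparison between $BP_{a_{n}}X_{n}$ and $\pi_{a_{n}}(B \otimes X'_{n})$, the homology of the underlying differential comodule.

\end{document}
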